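\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theoremABC}{Theorem}
\renewcommand{\thetheoremABC}{\Alph{theoremABC}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\title[Systolic inequality for nonpositively curved manifolds]
{Brownian motion and a Blichfeldt-type systolic inequality for
nonpositively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{systole, systolic volume, nonpositive curvature, sphere packing}

\begin{document}

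\begin{abstract}
We prove that the volume of a closed nonpositively curved $n$-manifold
exceeds that of the Euclidean ball whose diameter is the systole by a
factor of at least $1.233^n$, once $n$ is large. The classical embedded
ball bound is thus exponentially far from optimal, as Blichfeldt showed
for flat tori. The same gain holds over hyperbolic balls under a negative
upper curvature bound. The proof combines time reversal of Brownian motion
with the midpoint inequality of nonpositive curvature.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian $n$-manifold which is not simply
connected, and let $\sys(M)$ be the least length of a noncontractible loop
in~$M$. The systolic volume of $M$ is the scale-invariant ratio
\[
\sigma(M)=\frac{\vol(M)}{\sys(M)^n}.
\]
If the sectional curvature is nonpositive, every open ball of radius
$\frac12\sys(M)$ in the universal cover embeds in~$M$. G\"unther's
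comparison theorem~\cite{Gu} then gives
\begin{equation}\label{eq:ball}
\sigma(M)\geq \frac{\omega_n}{2^n},
\end{equation}
where $\omega_n$ is the volume of the Euclidean unit ball. The basic
question is how much more volume $M$ must have.

For surfaces, \eqref{eq:ball} reads $\sigma(M)\geq\frac\pi4$. Katz and
Sabourau raised this to the optimal value $\frac{\sqrt3}{2}$
in~\cite{KS24}, and to $1$ for surfaces other than the torus
in~\cite{KS26}. They also found the optimal constants in genus
two~\cite{KS06} and on Dyck's surface~\cite{KS15}. For orientable surfaces
of positive genus, Loewner's bound $\frac{\sqrt3}{2}$ is now known without
a curvature assumption, by Chodosh--Vikman~\cite{CV} and Li~\cite{Li}.
These works rest on the Gauss--Bonnet formula, Euler's formula or
uniformization, and are confined to dimension two.

In high dimension, much more is known in constant curvature. For flat tori,
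\eqref{eq:ball} is Minkowski's theorem. Blichfeldt~\cite{Bl} improved it by
the factor $(\sqrt2-o(1))^n$, and Kabatiansky and Levenshtein~\cite{KL} by
the factor $2^{0.599n}$; see \cite{OAI} and~\cite{Zu} for the latest
exponents. Cohn and Zhao~\cite{CZ} established the
Kabatiansky--Levenshtein bound for ball packings of hyperbolic space. The
proofs use linear algebra or harmonic analysis on the model space. In
variable curvature, we know of no earlier improvement of~\eqref{eq:ball} by
an exponential factor. The curvature-free inequalities of Gromov~\cite{Gr}
and Nabutovsky~\cite{Na} are weaker than~\eqref{eq:ball}.

\medskip

We obtain such an improvement for all nonpositively curved manifolds. Set
\[
c_0=\sqrt{(\sqrt3-1)\,e^{\sqrt3-1}}\simeq1.2337.
\]

\begin{theoremABC}\label{A}
Let $1<c<c_0$. For all sufficiently large $n$, every closed $n$-manifold
$M$ of nonpositive sectional curvature satisfies
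\[
\sigma(M)\geq c^n\,\frac{\omega_n}{2^n}.
\]
In particular, for large $n$,
\[
\sys(M)^2\leq 2.63\,\frac{n}{2\pi e}\,\vol(M)^{2/n}.
\]
\end{theoremABC}

Inequality~\eqref{eq:ball} gives $4+o(1)$ in place of $2.63$. By the
Minkowski--Hlawka theorem, flat tori show that the constant cannot be less
than~$1$. Theorem~\ref{A} requires no lower curvature bound and no
hypothesis on the topology of~$M$.

The Euclidean packing bounds do not transfer through the exponential map.
Indeed, the preimages of an orbit in a tangent space may be much closer to
one another than the systole, and a Voronoi cell may be almost round. For
instance, glue the opposite sides of a regular Euclidean $4g$-gon. The
inscribed disk fills almost all of the resulting nonpositively curved cone
surface when $g$ is large. One has to use that the bound on the length of
loops holds at every basepoint.

The same gain occurs under a negative upper curvature bound. Denote by
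$V_\kappa^n(r)$ the volume of a ball of radius $r$ in the simply connected
$n$-dimensional space form of curvature~$-\kappa^2$.

\begin{theoremABC}\label{B}
Let $\kappa\geq0$ and $1<c<c_0$. There is an integer $n_0=n_0(\kappa,c)$
such that every closed manifold $M$ of dimension $n\geq n_0$, with unit
systole and sectional curvature at most $-\kappa^2$, satisfies
\[
\vol(M)\geq c^n\,V_\kappa^n(\tfrac12).
\]
\end{theoremABC}

Theorem~\ref{A} is the case $\kappa=0$. The proof of Theorem~\ref{B}
follows a Brownian path in the universal cover, started at a random point,
and has three steps.

First, we attach an entropy to each time interval of the path. Reversing
time shows that moving away from a point costs entropy. Moreover, a long
interval gains entropy no faster than a shorter one with the same end.

Second, once the entropy exceeds the level set by $\vol(M)$, the endpoint
of the path can be explained equally well by two different lifts of the
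starting point. These lifts are at least a systole apart, so the endpoint
is unusually close to their midpoint. This forces the entropy to grow fast.

Third, every instant is the end of an interval reaching this level. Hence
the entropy has been growing fast from the start. It then reaches the level
at a smaller distance than we had assumed, which gives a contradiction.

\medskip

Several ingredients have well-known ancestors. Averaging over the basepoint
plays the role of the Liouville average in~\cite{KS24}. The two estimates
of the first step are pathwise forms of the concavity of entropy~\cite{KV}
and of the inequality between speed and entropy~\cite{Ka,Le}. We prove the
second of them with the forward and backward martingales of Lyons and
Zheng~\cite{LZ}. The second step is a probabilistic relative of Lieb's
estimate for the lowest eigenvalue of an intersection of two
domains~\cite{Lieb}. Resampling the lift from its conditional law is a
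standard device in information theory.

Our results are asymptotic. We do not estimate $n_0$ and do not claim that
$c_0$ is optimal; see Remark~\ref{rem:loss}. In particular, we obtain
nothing new on the problem left open in~\cite{KS26}, namely the third
smallest minimal systolic area of nonpositively curved surfaces.

\section{Brownian paths and their entropy}

\subsection{Setting}

Fix $\kappa\geq0$ and put
\[
\sn(r)=\frac{\sinh\kappa r}{\kappa},\qquad \cs(r)=\cosh\kappa r,\qquad
h(r)=\frac{\cs(r)}{\sn(r)},
\]
with $\sn(r)=r$ if $\kappa=0$. The function $h=(\log\sn)'$ decreases from
$+\infty$ to~$\kappa$ and satisfies $h'=\kappa^2-h^2$. From
$V_\kappa^n(r)=n\omega_n\int_0^r\sn^{n-1}$ we get
\begin{equation}\label{eq:model}
\omega_n\,\frac{\sn(r)^n}{\cs(r)}\leq V_\kappa^n(r)\leq\omega_n\sn(r)^n.
\end{equation}

Suppose that Theorem~\ref{B} fails. Then, for infinitely many $n\geq2$,
there is a closed $n$-manifold $M=M_n$ with unit systole and curvature at
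most $-\kappa^2$ whose volume $V$ satisfies
\begin{equation}\label{eq:small}
V\leq\omega_n b^n,\qquad\text{where } b=c\,\sn(\tfrac12).
\end{equation}
Choose a level $v$ with
\begin{equation}\label{eq:v}
\log b<v<\log\bigl(c_0\sn(\tfrac12)\bigr).
\end{equation}
All limits are taken as $n\to\infty$ along this sequence. Times, radii and
other real parameters never depend on~$n$.

Let $X$ be the universal cover of $M$, with distance $d$, deck group
$\Gamma$ and a Borel fundamental domain~$\F$. We have $d(x,\gamma x)\geq1$
for all $x\in X$ and $\gamma\neq1$. Thus every open ball of radius
$\frac12$ in $X$ has volume at most~$V$.

\subsection{Entropy of a time interval}

Let $(Z_t)_{t\geq0}$ be the Brownian motion on $X$ with generator
$\frac1{2n}\Delta$, with $Z_0$ uniformly distributed in~$\F$. It is defined
for all time since $M$ is closed. Its transition density $p_t(x,y)$ is
positive, symmetric and invariant under the diagonal action of~$\Gamma$.
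For $0\leq s<t$, define the \emph{displacement} and the \emph{entropy} of
the interval $[s,t]$ by
\[
r(s,t)=d(Z_s,Z_t),\qquad
u(s,t)=-\frac1n\log\bigl(\omega_n\,p_{t-s}(Z_s,Z_t)\bigr).
\]
In Euclidean space, these are close to $\sqrt{t-s}$ and $\log\sqrt{t-s}$
for large~$n$. The projection of $Z$ to $M$ is stationary. Therefore the
joint law of these variables is unchanged by a shift of time.

We use the comparison theorem of Debiard, Gaveau and Mazet~\cite{DGM} (see
also~\cite[\S4.5]{Hs}). It states that on a complete simply connected
manifold of curvature at most $-a^2\leq0$, the heat kernel $p_t(x,y)$ is at
most the heat kernel of the space form of curvature $-a^2$, evaluated at
distance $d(x,y)$. Taking $a=0$ and using
$\omega_n\leq(2\pi e/n)^{n/2}$, we obtain
\begin{equation}\label{eq:gauss}
\omega_n\,p_t(x,y)\leq\Bigl(\frac et\Bigr)^{n/2}
\exp\Bigl(-\frac{n\,d(x,y)^2}{2t}\Bigr).
\end{equation}
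In particular,
\begin{equation}\label{eq:long}
u(0,T)>v\qquad\text{whenever } T>e^{2v+1}.
\end{equation}
Now take $a=\kappa$. The model kernel has mass one and decreases with the
distance~\cite{CY}, so its value at distance at least $R$ is at most
$1/V_\kappa^n(R)$. By~\eqref{eq:model},
\begin{equation}\label{eq:far}
r(s,t)\geq R\quad\Longrightarrow\quad
u(s,t)\geq\log\sn(R)-\tfrac1n\log\cs(R).
\end{equation}

We say that an event holds \emph{with high probability} if its probability
tends to~$1$. For random variables $A$, $B$ and an event $\Omega$, we write
\[
A\gtrsim B\ \text{ on }\Omega
\]
if $\Pr(\Omega\cap\{A<B-\delta\})\to0$ for every $\delta>0$. We omit
$\Omega$ when it is the whole space. A fixed finite number of such
inequalities may be added, and their indices may be chosen at random from a
fixed finite set. By Markov's inequality,
\begin{equation}\label{eq:markov}
\E\,e^{-nW}=1\quad\Longrightarrow\quad W\gtrsim0.
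\end{equation}

\begin{lemma}\label{lem:short}\mbox{}
\begin{enumerate}
\item For all $s<t$, we have
$\Pr\bigl(u(s,t)>v,\ r(s,t)<\frac12\bigr)\to0$.
\item Let $\eta>0$. For every sufficiently small $\eps>0$, we have
$r(s,s+\eps)\leq\eta$ with high probability.
\end{enumerate}
\end{lemma}

\begin{proof}
The probability in (1) is an average of integrals of a density less than
$e^{-nv}/\omega_n$ over sets of volume at most~$V$. It is therefore at most
$(be^{-v})^n$, which tends to zero.

For (2), choose a maximal $\frac18$-separated subset of~$X$. The open balls
of radius $\frac1{16}$ about its points are disjoint and have volume at
least $\omega_n16^{-n}$. By~\eqref{eq:small}, at most $(16b)^n$ of these
points lie in a given ball of radius~$\frac38$. Hence every ball of radius
$\frac14$ is covered by at most $(16b)^n$ balls of radius $\frac18$. Since
$X$ is geodesic, every ball of radius $\frac14+R$ is covered by that many
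balls of radius $\frac18+R$. By induction,
\[
\vol B(x,R)\leq\omega_n\,e^{Cn(1+R)}
\]
for all $x$ and $R$, where $C$ depends only on~$b$. Summing
\eqref{eq:gauss} over shells of width $\eta$, we find that
$\Pr(r(s,s+\eps)>\eta)$ is at most
\[
\sum_{j\geq1}\exp\Bigl(n\Bigl[C\bigl(1+(j+1)\eta\bigr)
+\frac{1-\log\eps}2-\frac{j^2\eta^2}{2\eps}\Bigr]\Bigr).
\]
If $\eps$ is small in terms of $C$ and $\eta$, the bracket is at most $-j$
for all $j\geq1$, and the sum tends to zero.
\end{proof}

\section{Entropy growth and time reversal}

\subsection{Nested intervals}

The first lemma compares two intervals with the same end.

\begin{lemma}\label{lem:nested}
If $s<s'<t<t'$, then
\[
u(s',t')-u(s',t)\gtrsim u(s,t')-u(s,t).
\]
\end{lemma}

\begin{proof}
Let $W$ be the left-hand side minus the right-hand side, and let $x,y,z,w$
be the positions at the times $s,s',t,t'$. Then
\[
e^{-nW}=\frac{p_{t'-s'}(y,w)\,p_{t-s}(x,z)}{p_{t-s'}(y,z)\,p_{t'-s}(x,w)}.
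\]
Given $x$, the triple $(y,z,w)$ has density
$p_{s'-s}(x,y)\,p_{t-s'}(y,z)\,p_{t'-t}(z,w)$. Its product with $e^{-nW}$ is
\[
\frac{\bigl[p_{s'-s}(x,y)\,p_{t'-s'}(y,w)\bigr]
\bigl[p_{t-s}(x,z)\,p_{t'-t}(z,w)\bigr]}{p_{t'-s}(x,w)}.
\]
Integrating in $y$ and $z$ leaves $p_{t'-s}(x,w)$, whose integral in $w$
is~$1$. We conclude by~\eqref{eq:markov}.
\end{proof}

\subsection{The cost of moving away from a point}

The next lemma will be applied twice, so we state it with an auxiliary
random variable~$Y$. For each $n$, let $(\mathcal Y,\mu)$ be a
$\sigma$-finite measure space and $m\colon\mathcal Y\to X$ a measurable
map. Let $f_0$ and $f_1$ be positive probability densities on
$\mathcal Y\times X$. Draw $(Y,\zeta_0)$ with density $f_0$, and then run a
Brownian path $(\zeta_s)_{0\leq s\leq\eps}$ from~$\zeta_0$. Put
\[
W=\frac1n\log\frac{f_0(Y,\zeta_0)}{f_1(Y,\zeta_\eps)},\qquad
D=d(m(Y),\zeta_\eps)-d(m(Y),\zeta_0).
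\]

\begin{lemma}\label{lem:reversal}\mbox{}
\begin{enumerate}
\item For every $\lambda\geq0$, we have
$W\gtrsim2\lambda D-\frac12\lambda^2\eps$.
\item Let $\rho,\eta>0$ and suppose that $\eps\,h(\rho+\eta)\leq2\eta$. Then
\[
W\gtrsim\tfrac12h(\rho+\eta)^2\eps\quad\text{on }
\{d(m(Y),\zeta_0)\leq\rho\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda$ be the measure on paths of duration $\eps$ obtained by
starting Brownian motion from the Riemannian volume of~$X$. Since $p_t$ is
symmetric, $\Lambda$ is invariant under time reversal. The law of
$(Y,\zeta)$ is $\mathbb P=f_0(Y,\zeta_0)\,\mu\otimes\Lambda$. Under the
probability measure
\[
\mathbb Q=f_1(Y,\zeta_\eps)\,\mu\otimes\Lambda=e^{-nW}\,\mathbb P,
\]
the reversed path is a Brownian path given $(Y,\zeta_\eps)$.

The function $\varphi=d(m(Y),\cdot)$ is smooth away from $m(Y)$, a point
which the path almost surely avoids because $n\geq2$. It satisfies
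$|\nabla\varphi|=1$ and, by Laplacian comparison,
$\Delta\varphi\geq(n-1)h(\varphi)>0$. Set
\[
A_s=\frac1{2n}\int_0^s\Delta\varphi(\zeta_\tau)\,d\tau,\qquad
N_s=\varphi(\zeta_s)-\varphi(\zeta_0)-A_s.
\]
By It\^o's formula and L\'evy's characterization, $\sqrt n\,N$ is a
standard real Brownian motion under~$\mathbb P$. Thus
$\sup_{s\leq\eps}|N_s|\to0$ in probability. The same argument for the
reversed path shows that
\[
\widehat N=\varphi(\zeta_0)-\varphi(\zeta_\eps)-A_\eps=N_\eps-2D
\]
is a centered Gaussian variable of variance $\eps/n$ under~$\mathbb Q$.
Therefore,
\[
\E_{\mathbb P}\,e^{-n(W+\lambda\widehat N+\lambda^2\eps/2)}
=e^{-n\lambda^2\eps/2}\,\E_{\mathbb Q}\,e^{-n\lambda\widehat N}=1,
\]
and (1) follows from~\eqref{eq:markov}.

For (2), put $\lambda=h(\rho+\eta)$ and assume $\varphi(\zeta_0)\leq\rho$.
If $\varphi\leq\rho+\eta$ along the whole path, then
$A_\eps\geq\frac{n-1}{2n}\lambda\eps$. Otherwise
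$\varphi(\zeta_s)>\rho+\eta$ for some~$s$, and
\[
A_\eps\geq A_s\geq\eta-N_s\geq\tfrac12\lambda\eps-N_s.
\]
Hence $D=A_\eps+N_\eps\gtrsim\frac12\lambda\eps$ on the given event.
Substituting in (1) completes the proof.
\end{proof}

For the first application, let $t>0$ and take $Y=m(Y)=Z_0$,
$\zeta_s=Z_{t+s}$, $f_0=p_t/V$ and $f_1=p_{t+\eps}/V$. For all $\eps>0$ and
$\lambda\geq0$, we get
\begin{equation}\label{eq:speed}
u(0,t+\eps)-u(0,t)\gtrsim
2\lambda\bigl(r(0,t+\eps)-r(0,t)\bigr)-\tfrac12\lambda^2\eps.
\end{equation}
The case $\lambda=0$ reads
\begin{equation}\label{eq:mono}
u(0,t+\eps)\gtrsim u(0,t).
\end{equation}

\section{Two lifts and their midpoint}

For $R>\frac12$, define $\rho(R)>0$ and $q(R)$ by
\begin{equation}\label{eq:q}
\sn(\rho(R))^2=\frac{\sn(R)^2-\sn(\frac12)^2}{\cs(\frac12)^2},\qquad
q(R)^2=\frac{h(\rho(R))^2}{2}
=\frac{\cs(R)^2}{2\bigl(\sn(R)^2-\sn(\frac12)^2\bigr)},
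\end{equation}
with $q(R)>0$. The function $q$ is continuous and tends to $+\infty$ as $R$
decreases to~$\frac12$. We set $q(\frac12)=+\infty$.

Suppose that $d(x,x')\geq1$ and that $z$ is within distance $R$ of both $x$
and~$x'$. Then the midpoint $m$ of the segment $[x,x']$ satisfies
\begin{equation}\label{eq:mid}
d(m,z)\leq\rho(R).
\end{equation}
Indeed, $X$ is a $\mathrm{CAT}(-\kappa^2)$ space~\cite[Part~II]{BH}, and the
formula for a median in the model plane gives
$d(m,z)^2\leq R^2-\frac14$ if $\kappa=0$, and
$\cs(d(m,z))\leq\cs(R)/\cs(\frac12)$ if $\kappa>0$.

The following proposition is the main estimate. It says that above the
level $v$, entropy grows at a rate which becomes infinite as the
displacement approaches half the systole.

\begin{proposition}\label{prop:two}
Let $R>\frac12$ and $0<q<q(R)$. There is $\eps_0>0$ such that, for all
$t>0$ and $0<\eps\leq\eps_0$,
\[
u(0,t+\eps)-u(0,t)\gtrsim\tfrac12q^2\eps
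\quad\text{on }\{u(0,t)>v,\ r(0,t)\leq R\}.
\]
\end{proposition}

\begin{proof}
Write $\rho=\rho(R)$. Choose $\eta>0$ with $h(\rho+\eta)^2\geq2q^2$, and put
$\eps_0=2\eta/h(\rho+\eta)$. Fix $t$, $\eps$ and $\delta>0$. Let $B$ be the
set of triples $(x,z,w)\in X^3$ such that
\[
\omega_n\,p_t(x,z)<e^{-nv},\qquad d(x,z)\leq R,\qquad
\frac1n\log\frac{p_t(x,z)}{p_{t+\eps}(x,w)}<\tfrac12q^2\eps-\delta.
\]
From now on $(x,z,w)$ stands for $(Z_0,Z_t,Z_{t+\eps})$. We have to show
that $\Pr((x,z,w)\in B)\to0$.

\smallskip
\emph{A second lift.} The heat kernel of $M$ lifts to the function
\[
P_t(x,z)=\sum_{\gamma\in\Gamma}p_t(\gamma x,z),
\]
which is $\Gamma$-invariant in each variable. For a $\Gamma$-invariant
function $G\geq0$ on $X$, cutting $X$ into translates of $\F$ gives
\begin{equation}\label{eq:unfold}
\int_XG(z)\,\frac{p_t(x,z)}{P_t(x,z)}\,dz=\int_\F G(z)\,dz.
\end{equation}
Given the Brownian path, choose $\gamma\in\Gamma$ at random with
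probability $p_t(\gamma x,z)/P_t(x,z)$. The conditional probability that
$(\gamma x,z,w)\in B$ is
\[
\beta(x,z,w)=\sum_{\gamma\in\Gamma}
\frac{p_t(\gamma x,z)}{P_t(x,z)}\,\mathbf 1_B(\gamma x,z,w).
\]
The set $B$ is invariant under the diagonal action of~$\Gamma$. So is
$\beta$, which is also invariant under the action on $x$ alone.

In the integral of a diagonally invariant function, we may restrict $z$ to
$\F$ instead of~$x$. For such a function $F\geq0$, this yields
\[
\E F=\frac1V\int_{z\in\F}\int_{w\in X}\int_{x\in\F}
\sum_{\gamma\in\Gamma}F(\gamma x,z,w)\,p_t(\gamma x,z)\,p_\eps(z,w)
\,dx\,dw\,dz.
\]
This formula shows that $\E\mathbf 1_B=\E\beta$ and
$\E(\mathbf 1_B\beta)=\E\beta^2$. Let $\Omega$ be the event that both
$(x,z,w)$ and $(\gamma x,z,w)$ lie in~$B$. By the Cauchy--Schwarz
inequality,
\begin{equation}\label{eq:CS}
\Pr(\Omega)=\E\beta^2\geq(\E\beta)^2=\Pr\bigl((x,z,w)\in B\bigr)^2.
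\end{equation}
It suffices to prove that $\Pr(\Omega)\to0$.

\smallskip
\emph{The two lifts are distinct.} On $B$ we have
$p_t(x,z)<e^{-nv}/\omega_n$. By~\eqref{eq:unfold} with $G=1$,
\begin{equation}\label{eq:distinct}
\Pr(\Omega\cap\{\gamma=1\})\leq\frac{e^{-nv}}{\omega_n}\,
\E\frac1{P_t(x,z)}=\frac{e^{-nv}\,V}{\omega_n}\leq(be^{-v})^n
\longrightarrow0.
\end{equation}

\smallskip
\emph{The midpoint.} Apply Lemma~\ref{lem:reversal} with
$Y=(x,\gamma)\in\F\times\Gamma$, with $m(Y)$ the midpoint of $[x,\gamma x]$,
and with $\zeta_s=Z_{t+s}$. The choice of $\gamma$ involves only $x$ and
$z$, so $\zeta$ is a Brownian path given $(Y,z)$. The density of $(Y,z)$ is
\[
f_0(x,\gamma,z)=\frac{p_t(x,z)\,p_t(\gamma x,z)}{V\,P_t(x,z)}.
\]
Define $f_1$ by the same formula with $t+\eps$ in place of~$t$. Then
\begin{equation}\label{eq:W}
W=\frac1n\log\frac{p_t(x,z)}{p_{t+\eps}(x,w)}
+\frac1n\log\frac{p_t(\gamma x,z)}{p_{t+\eps}(\gamma x,w)}
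+\frac1n\log\frac{P_{t+\eps}(x,w)}{P_t(x,z)}.
\end{equation}
Integrating first in $w$ and then using~\eqref{eq:unfold}, we get
\[
\E\frac{P_{t+\eps}(x,w)}{P_t(x,z)}
=\E\frac{P_{t+2\eps}(x,z)}{P_t(x,z)}
=\frac1V\int_\F\int_\F P_{t+2\eps}(x,z)\,dz\,dx=1.
\]
Hence the last term of~\eqref{eq:W} is at most $\delta$ with high
probability. On $\Omega$, each of the first two terms is less than
$\frac12q^2\eps-\delta$. Thus $W<q^2\eps-\delta$ on $\Omega$, outside an
event whose probability tends to zero.

On the other hand, on $\Omega\cap\{\gamma\neq1\}$ we have
$d(x,\gamma x)\geq1$, so $d(m(Y),z)\leq\rho$ by~\eqref{eq:mid}. By
Lemma~\ref{lem:reversal}(2),
\[
W\gtrsim\tfrac12h(\rho+\eta)^2\eps\geq q^2\eps
\quad\text{on }\Omega\cap\{\gamma\neq1\}.
\]
The two bounds on $W$ force $\Pr(\Omega\cap\{\gamma\neq1\})\to0$. Together
with \eqref{eq:CS} and~\eqref{eq:distinct}, this proves the proposition.
\end{proof}

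\section{Critical radius and volume lower bound}

Call a number $R>0$ \emph{admissible} if, for every $t>0$,
\[
\Pr\bigl(u(0,t)\leq v,\ r(0,t)>R\bigr)\longrightarrow0.
\]
Let $R_*$ be the infimum of the admissible numbers. Every $R>R_*$ is
admissible. By~\eqref{eq:far}, $R$ is admissible as soon as $\sn(R)>e^v$.
In view of~\eqref{eq:v}, we have
\begin{equation}\label{eq:Rstar}
\sn(R_*)\leq e^v<c_0\sn(\tfrac12).
\end{equation}
We will reach a contradiction by finding an admissible number less
than~$R_*$.

\subsection{Fast growth below the level $v$}

We first remove the condition on the entropy from
Proposition~\ref{prop:two}.

\begin{lemma}\label{lem:all}
We have $R_*\geq\frac12$. Moreover, let $0<q<q(R_*)$. For every
sufficiently small $\eps>0$ and every integer $k\geq1$,
\[
u(0,(k+1)\eps)-u(0,k\eps)\gtrsim\tfrac12q^2\eps
\quad\text{on }\{r(0,k\eps)\leq R_*\}.
\]
\end{lemma}

\begin{proof}
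Let $R>R_*$ and choose $0<\eta<\min(R-R_*,\frac12)$, so that $R-\eta$ is
admissible. Take $\eps$ small enough for Lemma~\ref{lem:short}(2) to hold
with this~$\eta$. Given $k$, pick an integer $J>k$ such that
$T=J\eps>e^{2v+1}$. For $1\leq j\leq J$, write
\[
u^j=u(T-j\eps,T),\qquad r^j=r(T-j\eps,T).
\]
These intervals have the same end, and $u^J>v$ by~\eqref{eq:long}.

On the event $\{u^k\leq v\}$, let $j$ be the least index greater than $k$
with $u^j>v$. Then $u^{j-1}\leq v$. Since $R-\eta$ is admissible, outside
an event whose probability tends to zero we have
\begin{equation}\label{eq:cross}
u^j>v\quad\text{and}\quad r^j\leq r^{j-1}+\eta\leq R.
\end{equation}

Take $k=1$. By Lemma~\ref{lem:short}, with high probability we have
$r^1\leq\eta<\frac12$, hence $u^1\leq v$, and also $r^j\geq\frac12$. Thus
\eqref{eq:cross} gives $R\geq\frac12$. As $R>R_*$ was arbitrary,
$R_*\geq\frac12$.

Now let $q<q(R_*)$, and choose $R>R_*$ so close to $R_*$ that $q<q(R)$.
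Assume also that $\eps\leq\eps_0$, where $\eps_0$ is given by
Proposition~\ref{prop:two}. Apply this proposition, after a shift of time,
to each of the finitely many intervals $[T-j\eps,T]$. By
Lemma~\ref{lem:nested} and~\eqref{eq:cross}, on $\{u^k\leq v\}$ we obtain
\[
u(T-k\eps,T+\eps)-u^k\gtrsim u(T-j\eps,T+\eps)-u^j\gtrsim\tfrac12q^2\eps.
\]
On $\{u^k>v,\ r^k\leq R_*\}$, the same lower bound follows directly from
Proposition~\ref{prop:two}. The two events cover $\{r^k\leq R_*\}$, and a
shift of time gives the statement.
\end{proof}

\subsection{Choice of the rate}

For $q>h(R_*)$, let $r_q\in(0,R_*)$ be defined by $h(r_q)=q$, and set
\[
H(q)=\log\sn(r_q)+q\,(R_*-r_q).
\]
This is the entropy reached at distance $R_*$ by following the model value
$\log\sn(r)$ up to $r_q$ and continuing with slope~$q$.

\begin{lemma}\label{lem:rate}
There is a number $q$ with $h(R_*)<q<q(R_*)$ and $H(q)>v$.
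\end{lemma}

\begin{proof}
As $q\to\infty$, we have $r_q\sim1/q$ and $H(q)\to\infty$. This settles the
case $R_*=\frac12$.

Suppose that $R_*>\frac12$, and put
\[
h_*=h(R_*),\qquad y=\frac{\sn(R_*)^2}{\sn(\frac12)^2},\qquad
w=\sqrt{\frac{y}{2(y-1)}}.
\]
By~\eqref{eq:q}, we have $q(R_*)=wh_*$. By~\eqref{eq:Rstar}, we have
$1<y<c_0^2<2$, so $w>1$. Since $H$ is continuous, it suffices to prove that
$H(q)>v$ for $q=wh_*$. The substitution $\xi=h(r)$ gives
\begin{align*}
H(q)-\log\sn(R_*)&=\int_{r_q}^{R_*}\bigl(q-h(r)\bigr)\,dr
=\int_{h_*}^{wh_*}\frac{wh_*-\xi}{\xi^2-\kappa^2}\,d\xi\\
&\geq\int_{h_*}^{wh_*}\frac{wh_*-\xi}{\xi^2}\,d\xi=w-1-\log w.
\end{align*}
As $y=w^2/(w^2-\frac12)$, it follows that
\[
H(q)-\log\sn(\tfrac12)\geq w-1-\tfrac12\log\bigl(w^2-\tfrac12\bigr).
\]
On $(1,\infty)$, the right-hand side is minimal when $w^2-\frac12=w$, that
is, for $w=\frac{1+\sqrt3}2$. The minimum is
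\[
\tfrac12(\sqrt3-1)+\tfrac12\log(\sqrt3-1)=\log c_0.
\]
Hence $H(q)\geq\log(c_0\sn(\frac12))>v$.
\end{proof}

\subsection{Proof of the theorems}

Let $q$ be given by Lemma~\ref{lem:rate}. Choose $R'\in(r_q,R_*)$ close to
$R_*$, and $\eta>0$ small, so that
\begin{equation}\label{eq:margin}
\log\sn(r_q)+q\,(R'-r_q-\eta)>v.
\end{equation}
We claim that $R'$ is admissible.

Fix $t>0$. Let $\eps=t/J$, where the integer $J$ is so large that
Lemma~\ref{lem:all} holds for $q$ and Lemma~\ref{lem:short}(2) holds
for~$\eta$. For $1\leq j\leq J$, write $u_j=u(0,j\eps)$ and
$r_j=r(0,j\eps)$, and put $r_0=0$. With high probability,
$|r_{j+1}-r_j|\leq\eta$ for all $0\leq j<J$.

Adding the inequality of Lemma~\ref{lem:all} to~\eqref{eq:speed} with
$\lambda=q$, and dividing by two, we obtain, for $1\leq j<J$,
\begin{equation}\label{eq:slope}
u_{j+1}-u_j\gtrsim q\,(r_{j+1}-r_j)\quad\text{on }\{r_j\leq R_*\}.
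\end{equation}

Consider the event $\{r_J>R'\}$. Let $i$ be the first index at which the
displacement is at least $r_q$, and let $k$ be the first index at which it
exceeds~$R'$. Then $1\leq i\leq k\leq J$. By~\eqref{eq:far}, we have
$u_i\gtrsim\log\sn(r_q)$. Outside an event whose probability tends to zero,
the displacement $r_i$ exceeds the radius $r_q$ by at most~$\eta$. For
$i\leq j<k$ we have $r_j\leq R'<R_*$, so \eqref{eq:slope} applies. Summing
over these $j$ and using~\eqref{eq:mono}, we find
\[
u_J\gtrsim u_k\gtrsim u_i+q\,(r_k-r_i)
\gtrsim\log\sn(r_q)+q\,(R'-r_q-\eta)
\quad\text{on }\{r_J>R'\}.
\]
By~\eqref{eq:margin}, the probability that $u(0,t)\leq v$ and $r(0,t)>R'$
tends to zero. Thus $R'$ is admissible, although $R'<R_*$. This
contradiction proves Theorem~\ref{B}.

Taking $\kappa=0$ and rescaling the metric gives the first inequality of
Theorem~\ref{A}. The second follows, since
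$\omega_n^{-2/n}\sim\frac n{2\pi e}$ and $4/c_0^2\simeq2.628<2.63$. \qed

\begin{remark}\label{rem:loss}
In a flat manifold, the entropy at displacement $R$ grows at the rate
$\frac1{2R^2}$. Proposition~\ref{prop:two} then says that the level $v$
cannot be passed unless $\frac1{R^2}\geq\frac1{2R^2-1/2}$, that is, unless
$R\geq\frac1{\sqrt2}$. This recovers Blichfeldt's constant~$\sqrt2$. The
drop to $c_0$ occurs because, in variable curvature, we have only a lower
bound on the growth rate. Our argument does not exclude that the entropy is
Euclidean up to the distance $r_q$ and linear afterwards. We do not know
whether $\sqrt2$ is valid for all nonpositively curved manifolds, nor
whether flat manifolds minimize the systolic volume in this class when
$n\geq3$.
\end{remark}

\end{document}
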